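\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{maintheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\mdim}{\mathrm{mdim}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\ocap}{\mathrm{cap}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\Sep}{\mathrm{Sep}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\norm}[1]{\left\|#1\right\|}

\begin{document}

\title[Embedding problem of group actions]{Kolmogorov superpositions and the embedding problem of group actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
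Let a countable group $\Gamma$ act on a compact metric space $X$, and suppose that Meyerovitch's dynamical dimension of the action is smaller than $D/2$.
We prove that a generic continuous map $X\to[0,1]^D$ induces an embedding of $X$ in the shift on $([0,1]^D)^\Gamma$ if $\Gamma$ has subexponential growth, is virtually polycyclic, or more generally satisfies a weak doubling condition.
Neither freeness nor the marker property is assumed, and the constant $1/2$ cannot be improved.
This was known for $\Gamma=\Z$. For $\Gamma=\Z^k$ it removes the marker property from the theorem of Gutman, Qiao and Tsukamoto.
We also prove that their theorem, stated with mean dimension and the marker property, holds for free actions of all infinite virtually nilpotent groups.
The main new idea is to encode orbits by sliding sums of generic continuous functions. Two orbits with the same code must then differ on a set which grows exponentially.
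\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Let $\Gamma$ be a countable group. A \textbf{dynamical system} $(X,\Gamma,T)$ is an action $T$ of $\Gamma$ by homeomorphisms on a nonempty compact metric space $(X,d)$. We write $gx$ for $T^gx$.
For a natural number $D$, the group acts on $([0,1]^D)^\Gamma$ by the shift $(\gamma z)_g=z_{g\gamma}$.
The equivariant continuous maps from $X$ to this shift are exactly the maps
\[ I_f(x)=\bigl(f(gx)\bigr)_{g\in\Gamma},\qquad f\in C(X,[0,1]^D). \]
The \emph{embedding problem} asks when some $I_f$ is injective.

Gromov's mean dimension $\mdim(X)$ is an obstruction \cite{Gro99,LW00}.
For minimal $\Z$-actions, Lindenstrauss \cite{Lin99} proved that $\mdim(X)<D/36$ suffices for an embedding. Gutman and Tsukamoto \cite{GT20} replaced $D/36$ by $D/2$, which is optimal \cite{LT14}.

A system has the \textbf{marker property} if for every finite $L\subset\Gamma\setminus\{e\}$ there is an open set $U\subset X$, called an \textbf{$L$-marker}, such that $U\cap gU=\emptyset$ for $g\in L$ and $X=\bigcup_{g\in\Gamma}gU$. Free minimal systems have this property. Our starting point is \cite[Main Theorem 1]{GQT19}.

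\begin{theorem}[Gutman--Qiao--Tsukamoto, 2019]\label{thm:GQT}
Every $\Z^k$-action with the marker property and $\mdim(X)<D/2$ embeds in the shift on $([0,1]^D)^{\Z^k}$.
\end{theorem}

The last section of \cite{GQT19} raises the problems of removing the marker property and of treating noncommutative groups, in particular nilpotent ones. We address both.

\subsection{Embedding without markers}

Without markers, mean dimension is not the right invariant. Dranishnikov and Levin \cite{DL25} constructed a free $\Z$-action of mean dimension zero which embeds in no cubical shift.
Meyerovitch \cite{Mey26} then introduced the \emph{dynamical dimension} $\dim(X,T)$, reviewed in Subsection \ref{sub:dim}. It is infinite for this example, and it equals $\mdim(X)$ for $\Z^k$-actions with the marker property.
He proved that if $\dim(X,T)<D/2$, then a generic $I_f$ is injective up to null sets for every invariant measure, and is injective if the system is distal.
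For finite dimensional $X$, a sharp theorem for all groups is due to Gutman, Levin and Meyerovitch \cite{GLM25}.
For unrestricted systems, the strongest result we know is \cite[Theorem 1.1]{Shi26}.

\begin{theorem}[Shi, 2026]\label{thm:Shi}
If a $\Z$-action satisfies $\dim(X,T)<D/2$, then $I_f$ is an embedding for a dense $G_\delta$ set of $f\in C(X,[0,1]^D)$.
\end{theorem}

As far as we know, the corresponding statement was open already for $\Z^2$. We prove it for the following class of amenable groups.

\begin{definition}\label{def:moderate}
A countable group $\Gamma$ is \textbf{moderate} if for every finite set $K\subset\Gamma$ containing $e$ and every $\varepsilon>0$ there are a nonempty finite set $F\subset\Gamma$ and a natural number $m$ with
\[ |KF|\le(1+\varepsilon)|F|,\qquad |K^mF^{-1}F|\le\varepsilon(1+\varepsilon)^m|F|. \]
\end{definition}

We show in Subsection \ref{sub:groups} that the following groups are moderate.
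\begin{itemize}
\item Groups all of whose finitely generated subgroups have subexponential growth. These include $\Z^k$, all countable abelian, virtually nilpotent or locally finite groups, and the groups of intermediate growth.
\item Virtually polycyclic groups.
\item The lamplighter groups $A\wr\Z$ with $A$ finite, and the Baumslag--Solitar groups $BS(1,p)$ with $p\ge2$.
\end{itemize}

\begin{maintheorem}\label{main1}
Let $\Gamma$ be a moderate group and $(X,\Gamma,T)$ any dynamical system with
\[ \dim(X,T)<\frac D2. \]
Then the maps $f$ for which $I_f:X\to([0,1]^D)^\Gamma$ is an embedding form a dense $G_\delta$ subset of $C(X,[0,1]^D)$.
\end{maintheorem}

This contains Theorems \ref{thm:GQT} and \ref{thm:Shi}. Together with Theorem \ref{thm:Mey} (1) below, it shows that for these groups dynamical dimension is the only obstruction, as suggested in \cite{Mey26}.

\begin{corollary}
An action of a moderate group embeds in the shift on $([0,1]^D)^\Gamma$ for some $D$ if and only if $\dim(X,T)<\infty$.
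\end{corollary}

The constant $1/2$ and the strict inequality are optimal for every $\Gamma$. Indeed, the trivial action on the $m$-skeleton of a $(2m+2)$-simplex has dynamical dimension $m$, and by the van Kampen--Flores theorem it does not embed when $D=2m$. For $\Gamma=\Z^k$ and every $D$ there are even free minimal examples of dimension $D/2$ which do not embed \cite{LT14,GQT19}.

We have not been able to prove Main Theorem \ref{main1} for all amenable groups; see Section \ref{sec:open}.

\subsection{Embedding under the marker property}

Naryshkin \cite{Nar24} proved that $\mdim(X)<D/2$ suffices for free actions of amenable groups which have the uniform Rokhlin property and comparison. Gutman and Liu \cite{GuL26} showed that embeddings are then generic.
Naryshkin derived these two hypotheses from the marker property when all conjugacy classes of $\Gamma$ are finite, and asked what happens for other groups.
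Our second theorem extends Theorem \ref{thm:GQT}, with its original invariant, to nilpotent groups.

\begin{maintheorem}\label{main2}
Let $\Gamma$ be a countably infinite virtually nilpotent group. Every free action of $\Gamma$ with the marker property, in particular every free minimal action, has the uniform Rokhlin property and satisfies $\dim(X,T)=\mdim(X)$. Hence, if
\[ \mdim(X)<\frac D2, \]
then $I_f$ is an embedding for a dense $G_\delta$ set of $f\in C(X,[0,1]^D)$.
\end{maintheorem}

\subsection{Where is the difficulty beyond $\Z$?}

Two methods were available, and neither applies.

\begin{description}
\item[(1) Tilings]
The proofs in \cite{GQT19,Nar24} cut each orbit into finite tiles and apply general position tile by tile. The systems of Main Theorem \ref{main1} may have fixed points, or may be free and have no markers \cite{TTY22}. So there are no tiles to use.

\item[(2) Linear filters]
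Shi codes orbits by sparse sequences and applies a generic convolution operator, which he shows to be injective on such sequences. This fails in higher rank. For example, on $\Z^{2D}$ consider the $D$ filters with symbols
\[ 1+e^{\sqrt{-1}\,\theta_{2j-1}}+e^{\sqrt{-1}\,\theta_{2j}}\qquad(1\le j\le D). \]
The symbols have a transverse common zero on the torus. So every nearby family of filters annihilates a nonzero bounded scalar signal, however large $D$ is.
\end{description}

We keep Shi's sparse code $\varphi$, but replace the linear filter by a sum
\[ x\mapsto\sum_{k\in K}H_k\bigl(\varphi(kx)\bigr) \]
of \emph{generic continuous} functions $H_k$.
We study it through step functions with rationally independent values, whose transition zones rarely overlap. This device comes from the superposition theorem of Kolmogorov \cite{Kol57} and Ostrand \cite{Ost65}, and its use with the Baire theorem from Kahane \cite{Kah75}. Covers of Kolmogorov--Ostrand type were used for dynamical embeddings by Levin \cite{Lev23} and Meyerovitch \cite{Mey26}.
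The new point is Proposition \ref{prop:hall}, an inequality for the set on which two orbits with the same code differ. It forces this set to grow exponentially. Playing such growth against the growth of the group is familiar from the work of Downarowicz and Zhang on comparison \cite{DZ23}.

\subsection{Organization of the paper}

Section \ref{sec:prelim} contains preliminaries. Section \ref{sec:mainprop} reduces Main Theorem \ref{main1} to a perturbation statement and fixes notation. Section \ref{sec:step} introduces step functions. Section \ref{sec:expansion} proves the expansion inequality, which already settles groups of subexponential growth. Section \ref{sec:proof} treats all moderate groups. Main Theorem \ref{main2} is proved in Section \ref{sec:marker}, and Section \ref{sec:open} lists open problems.

\section{Preliminaries}\label{sec:prelim}

\subsection{Review of dynamical dimension}\label{sub:dim}

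For a finite open cover $\mathcal V$ of $X$ put $\ord(\mathcal V,x)=\#\{V\in\mathcal V\mid x\in V\}-1$. Following \cite{Mey26}, define
\[ \dim(X,T)=\sup_{\mathcal U}\ \inf_{\mathcal V}\ \sup_\mu\int_X\ord(\mathcal V,x)\,d\mu(x). \]
Here $\mathcal U$ runs over the finite open covers, $\mathcal V$ over those refining $\mathcal U$, and $\mu$ over the invariant Borel probability measures. The supremum of the empty set is $-\infty$.

Let $\Gamma$ be amenable. For a Borel set $Z$ put $\ocap(Z)=\sup_\mu\mu(Z)$. If closed sets $Z_j$ decrease to $Z$, then
\begin{equation}\label{eq:cap}
\ocap(Z_j)\to\ocap(Z).
\end{equation}
Indeed, if $\mu_j(Z_j)\ge a$ for all $j$, then a weak$^*$ limit point $\mu$ of $(\mu_j)$ satisfies $\mu(Z_i)\ge a$ for all $i$.

A \textbf{castle} is a finite family $(S_i,V_i)$ of nonempty finite sets $S_i\subset\Gamma$ and open sets $V_i\subset X$ such that the sets $gV_i$ $(g\in S_i)$ are all pairwise disjoint. Its \textbf{remainder} is the complement of their union.
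The action has the \textbf{uniform Rokhlin property} if for every nonempty finite $K\subset\Gamma$ and $\varepsilon>0$ there is a castle with $|KS_i\triangle S_i|<\varepsilon|S_i|$ for all $i$, whose remainder has capacity smaller than $\varepsilon$.

We quote two results. Mean dimension enters this paper only through the first.

\begin{theorem}[{\cite[Proposition 3.1, Theorems 8.1, 9.1, 9.2]{Mey26}}]\label{thm:Mey}
\leavevmode
\begin{enumerate}
\item If $X$ embeds in the shift on $([0,1]^D)^\Gamma$, then $\dim(X,T)\le D$.
\item A free action of a countably infinite amenable group with the uniform Rokhlin property satisfies $\dim(X,T)=\mdim(X)$.
\end{enumerate}
\end{theorem}

\begin{theorem}[{a case of \cite[Theorem 3.13]{KS20}}]\label{thm:KS}
Every free action of a countably infinite amenable group on a zero dimensional compact metric space has the uniform Rokhlin property.
\end{theorem}

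\subsection{A lemma on orbit sums}

\begin{lemma}\label{lem:sums}
Let a countable group $\Gamma$ act on a compact metric space $Y$. Let $\alpha>0$, and let $u:Y\to[0,\infty)$ be bounded and upper semicontinuous, with $\int u\,d\mu<\alpha$ for every invariant probability measure $\mu$.
\begin{enumerate}
\item There are a finite symmetric set $S\ni e$ and $\eta>0$ such that $\sum_{g\in E}u(gy)\le\alpha|E|$ for all $y\in Y$ and all finite $E\subset\Gamma$ with $|SE|\le(1+\eta)|E|$.
\item There is a finite symmetric set $K\ni e$ such that $\sum_{g\in E}u(gy)\le\alpha|KE|$ for all $y\in Y$ and all finite $E\subset\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose not, and let finite symmetric sets $S_j\ni e$ increase to $\Gamma$. There are $y_j$ and $E_j$ with $|S_jE_j|\le(1+1/j)|E_j|$ and $\sum_{g\in E_j}u(gy_j)>\alpha|E_j|$. A weak$^*$ limit point $\mu$ of the measures $|E_j|^{-1}\sum_{g\in E_j}\delta_{gy_j}$ is invariant. Upper semicontinuity gives $\int u\,d\mu\ge\alpha$, a contradiction.

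(2) Choose $r\ge1$ with $\alpha(1+\eta)^r\ge\sup u$ and put $K=S^r$. If $|S^{j+1}E|\le(1+\eta)|S^jE|$ for some $0\le j<r$, apply (1) to $S^jE$, which lies between $E$ and $KE$. Otherwise $|KE|\ge(1+\eta)^r|E|$, and the sum is at most $|E|\sup u\le\alpha|KE|$.
\end{proof}

\subsection{Examples of moderate groups}\label{sub:groups}

\begin{lemma}\label{lem:groups}
Let $N$ be a normal subgroup of a countable group $\Gamma$ such that all finitely generated subgroups of $\Gamma/N$ have subexponential growth. Suppose that $N$ is the union of finite symmetric sets $e\in L_0\subset L_1\subset\cdots$ with the following properties.
\begin{enumerate}
\item There is $C\ge 1$ such that $L_qL_q\subset L_{q+1}$ and $|L_{q+1}|\le C|L_q|$ for all $q$.
\item For each $g\in\Gamma$ there is $b\ge0$ such that $g^{-1}L_qg\subset L_{q+b}$ for all $q$.
\end{enumerate}
Then $\Gamma$ is moderate.
\end{lemma}

\begin{proof}
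Let $K$ and $\varepsilon$ be given. We may enlarge $K$ and assume it symmetric. Let $\beta(j)$ be the number of cosets of $N$ which meet $K^j$. It grows subexponentially. For fixed $j$ and all large $q$, the set $K^j$ is covered by $\beta(j)$ left translates of $L_q$. Hence
\begin{equation}\label{eq:beta}
|K^jL_q|\le C\beta(j)|L_q|\qquad\text{for fixed $j$ and all large $q$}.
\end{equation}
Choose $r$ with $C\beta(r)<(1+\varepsilon)^r$. Next choose $b$ which works in (2) for all $g\in K^{2r}$. Then choose $m\ge1$ with $C^{b+2}\beta(m+2r)\le\varepsilon(1+\varepsilon)^m$. Finally let $q$ be large.

By \eqref{eq:beta} we have $|K^rL_q|<(1+\varepsilon)^r|L_q|$. So for some $0\le j<r$ the set $F=K^jL_q$ satisfies $|KF|\le(1+\varepsilon)|F|$. Moreover $F^{-1}F\subset L_qK^{2r}L_q\subset K^{2r}L_{q+b+1}$. By \eqref{eq:beta} again,
\[ |K^mF^{-1}F|\le C\beta(m+2r)|L_{q+b+1}|\le C^{b+2}\beta(m+2r)|L_q|\le\varepsilon(1+\varepsilon)^m|F|. \qedhere \]
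\end{proof}

The lemma covers the groups listed in the introduction.
\begin{itemize}
\item For the first class take $N=\{e\}$.
\item A virtually polycyclic group has a finitely generated nilpotent normal subgroup $N$ with virtually abelian quotient (Mal'cev; see \cite{Seg83}). Let $L_q$ be the ball of radius $2^q$ in a word metric of $N$. Then (1) holds because $|L_q|$ is comparable to a fixed power of $2^q$ \cite{Bas72}, and (2) holds because automorphisms of $N$ are Lipschitz.
\item For $A\wr\Z$ take $L_q=\bigoplus_{|i|\le q}A$. For $BS(1,p)=\Z[1/p]\rtimes\Z$ take $L_q=\{a\in p^{-q}\Z\mid|a|\le p^q\}$.
\end{itemize}

\section{Main proposition}\label{sec:mainprop}

\subsection{Statement of the main proposition}

All norms below are supremum norms. We define $I_f$ for $f\in C(X,\R^D)$ by the same formula as before.

\begin{proposition}[Main Proposition]\label{prop:main}
Let $\Gamma$ be moderate and $\dim(X,T)<D/2$. For every $f\in C(X,\R^D)$ and $\delta>0$ there is $\tilde f\in C(X,\R^D)$ with $\|\tilde f-f\|<3\delta$ such that $I_{\tilde f}(x)=I_{\tilde f}(y)$ implies $d(x,y)<\delta$.
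\end{proposition}

For a compact set $P\subset X\times X$ put
\[ \Sep(P)=\{f\in C(X,\R^D)\mid I_f(x)\ne I_f(y)\text{ for all }(x,y)\in P\}. \]
This set is open, because its complement is the projection of a closed subset of $C(X,\R^D)\times P$ along the compact factor.

\begin{proof}[Proof of Main Theorem \ref{main1}, assuming Proposition \ref{prop:main}]
Put $P_j=\{(x,y)\mid d(x,y)\ge1/j\}$. By the proposition, $\Sep(P_j)$ is open and dense in $C(X,\R^D)$. The maps into $(0,1)^D$ form an open subset of $C(X,\R^D)$ which is dense in $C(X,[0,1]^D)$. So $\Sep(P_j)\cap C(X,[0,1]^D)$ is open and dense in $C(X,[0,1]^D)$. The intersection of these sets consists of the $f$ with $I_f$ injective, and the Baire theorem applies.
\end{proof}

\subsection{Strategy of the proof}

We code $X$ by a map $\varphi$ into a cube. Along any orbit, $\varphi$ has on average fewer than $D/2$ free parameters per site. So a pair of orbits has fewer than $D$.

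We approximate $f$ by a sliding sum of generic functions of $\varphi$. Suppose that two orbits have the same image, and let $A\subset\Gamma$ be the set of sites where their codes differ. Each site near $A$ imposes $D$ nontrivial equations. We show that each such equation uses up one parameter, and that this parameter belongs to a site \emph{of $A$}. Parameters are scarcer than equations, so $A$ must spread out at an exponential rate. In a group of subexponential growth this forces $A=\emptyset$.

In a moderate group it forces $A$ to be very sparse in $F^{-1}F$. We then add a much smaller sliding sum with window $F^{-1}$. It creates new equations at all sites of $F$, and a sparse set $A$ has too few parameters to solve them.

\subsection{Fixing the notation}\label{sub:notation}

From here to the end of Section \ref{sec:expansion}, $\Gamma$ is an arbitrary countable group and $\dim(X,T)<D/2$. Fix $f\in C(X,\R^D)$, $\delta>0$ and a number $\alpha>0$ with $2\dim(X,T)<\alpha<D$. Put $\lambda=D/\alpha>1$ and $[D]=\{1,\dots,D\}$.

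Choose an open cover $\mathcal V=\{V_0,\dots,V_n\}$, $n\ge1$, such that all $V_j$ and $f(V_j)$ have diameter smaller than $\delta$, and $\int\ord(\mathcal V,x)\,d\mu<\alpha/2$ for all invariant $\mu$. Empty members are allowed. Let $\psi_0,\dots,\psi_n$ be a partition of unity with closed supports $\supp\,\psi_j\subset V_j$. Define
\[ \varphi:X\to Q=[0,1]^n,\qquad \varphi=(\psi_0,\ \psi_0+\psi_1,\ \dots,\ \psi_0+\dots+\psi_{n-1}). \]
Each $\psi_j$ is an affine function of $\varphi$. This has two consequences.
\begin{itemize}
\item If $\varphi(x)=\varphi(y)$, then $x$ and $y$ lie in a common $V_j$. So by compactness there is $\delta_0>0$ such that
\begin{equation}\label{eq:delta0}
d(x,y)\ge\delta\ \Longrightarrow\ \norm{\varphi(x)-\varphi(y)}\ge\delta_0.
\end{equation}
\item Choose $x_j\in V_j$ for each nonempty $V_j$. Then $\sum_j\psi_jf(x_j)$ is within $\delta$ of $f$. So there is an affine map $G:Q\to\R^D$ with
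\begin{equation}\label{eq:G}
\norm{G\circ\varphi-f}<\delta.
\end{equation}
\end{itemize}

For $p\in Q$ let $o(p)$ be the number of \emph{distinct} values in the open interval $(0,1)$ among the coordinates of $p$. The function $o$ is lower semicontinuous and $o\le n$. We have
\[ o(\varphi(x))=\#\{j\mid\psi_j(x)>0\}-1\le\kappa(x):=\#\{j\mid x\in\supp\,\psi_j\}-1. \]
The function $\kappa$ is upper semicontinuous and $\kappa\le\ord(\mathcal V,\cdot)$.

When a pair $(x,y)\in X\times X$ is understood, we write, for $g\in\Gamma$,
\[ p_g=\varphi(gx),\quad q_g=\varphi(gy),\quad w(g)=o(p_g)+o(q_g), \]
and we call $A=\{g\in\Gamma\mid p_g\ne q_g\}$ the \textbf{difference set} of the pair.

The marginals of an invariant measure on $X\times X$ are invariant. So Lemma \ref{lem:sums} (2) applies to $u(x,y)=\kappa(x)+\kappa(y)$. It gives a finite symmetric set $K\ni e$, fixed from now on, such that
\begin{equation}\label{eq:supply}
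\sum_{g\in E}w(g)\le\alpha|KE|\qquad\text{for all pairs $(x,y)$ and all finite $E\subset\Gamma$}.
\end{equation}

\section{Step functions and their superpositions}\label{sec:step}

\begin{definition}\label{def:step}
Let $\mathcal I$ be a finite set and $\eta>0$. A family $H=(H_i)_{i\in\mathcal I}\in C(Q,\R)^{\mathcal I}$ is an \textbf{$\eta$-step family} if it comes with closed sets $C_i\subset Q$ satisfying the following.
\begin{enumerate}
\item Each $C_i$ is a finite disjoint union of closed sets of diameter smaller than $\eta$, called \textbf{cells}, and $H_i$ is constant on each cell of $C_i$.
\item These constants, taken over all $i$ and all cells, are linearly independent over $\mathbb Q$. In particular they are distinct.
\item $\#\{i\in\mathcal I\mid p\notin C_i\}\le o(p)$ for every $p\in Q$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:dense}
For each $\eta>0$ the $\eta$-step families are dense in $C(Q,\R)^{\mathcal I}$.
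\end{lemma}

\begin{proof}
Let $(H_i^0)$ and $\varepsilon>0$ be given. Decreasing $\eta$, we may assume that each $H_i^0$ varies by less than $\varepsilon$ on sets of diameter smaller than $\eta$.
Choose pairwise disjoint sets $J_i\subset(0,1)$, each a finite union of open intervals, such that all components of $[0,1]\setminus J_i$ are shorter than $\eta$. Put $C_i=([0,1]\setminus J_i)^n$, and let the cells be its components.
If $p\notin C_i$, then some coordinate of $p$ lies in $J_i$. The $J_i$ are disjoint subsets of $(0,1)$, so (3) holds.

Assign to each cell of $C_i$ a constant within $\varepsilon$ of a value of $H_i^0$ on that cell, in such a way that (2) holds. This defines $H_i$ on $C_i$ with $|H_i-H_i^0|\le2\varepsilon$. Extend $H_i-H_i^0$ to $Q$ with the same bound by Tietze's theorem.
\end{proof}

\begin{lemma}[No cancellation]\label{lem:gap}
Every step family $H$ has a \textbf{gap} $\gamma(H)>0$ with the following property. Let $\mathcal J\subset\mathcal I$, and let $a_i,b_i\in C_i$ for $i\in\mathcal J$. Then
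\[ \sum_{i\in\mathcal J}\bigl(H_i(a_i)-H_i(b_i)\bigr) \]
is zero if $a_i$ and $b_i$ share a cell for every $i\in\mathcal J$, and has absolute value at least $\gamma(H)$ otherwise.
\end{lemma}

\begin{proof}
In the second case the sum is a nontrivial integer combination of the constants in Definition \ref{def:step} (2), so it is nonzero. Only finitely many such sums occur.
\end{proof}

Let $W\subset\Gamma$ be finite and $H\in C(Q,\R)^{W\times[D]}$. We define the \textbf{superposition} $f_H\in C(X,\R^D)$ with window $W$ by
\[ f_H(x)_c=\sum_{k\in W}H_{k,c}\bigl(\varphi(kx)\bigr)\qquad(c\in[D]). \]
It depends continuously on $H$.

Fix a pair $(x,y)$. We call elements $g\in\Gamma$ \textbf{sites} and elements $(t,c)\in\Gamma\times[D]$ \textbf{outputs}. At the output $(t,c)$ we have
\begin{equation}\label{eq:output}
f_H(tx)_c-f_H(ty)_c=\sum_{k\in W}\bigl(H_{k,c}(p_{kt})-H_{k,c}(q_{kt})\bigr).
\end{equation}
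Let $H$ be a step family. We say that the site $g$ \textbf{blocks} the output $(t,c)$ for $H$ if $g=kt$ with $k\in W$ and at least one of $p_g,q_g$ lies outside $C_{k,c}$.

\begin{lemma}\label{lem:block}
A site $g$ blocks at most $w(g)$ outputs.
\end{lemma}

\begin{proof}
By Definition \ref{def:step} (3), at most $o(p_g)+o(q_g)$ indices $(k,c)$ satisfy $p_g\notin C_{k,c}$ or $q_g\notin C_{k,c}$. Each index determines the output $(k^{-1}g,c)$.
\end{proof}

\section{Expansion of the difference set}\label{sec:expansion}

In this section the window is the set $K$ of \eqref{eq:supply}. Put $\mathcal H=C(Q,\R)^{K\times[D]}$. This is a Banach space.

\begin{proposition}\label{prop:hall}
There is a dense $G_\delta$ set $\mathcal G\subset\mathcal H$ with the following property. If $H\in\mathcal G$ and $I_{f_H}(x)=I_{f_H}(y)$, then every finite subset $B$ of the difference set $A$ satisfies
\begin{equation}\label{eq:hall}
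D\,|KB|\le\sum_{g\in A\cap K^2B}w(g).
\end{equation}
\end{proposition}

\begin{proof}
Fix a nonempty finite set $B\subset\Gamma$ and $\eta>0$. Let $\mathcal E(B,\eta)$ be the set of $H\in\mathcal H$ for which some pair $(x,y)$ satisfies
\begin{enumerate}
\item[(a)] $I_{f_H}(x)=I_{f_H}(y)$;
\item[(b)] $\norm{p_b-q_b}\ge\eta$ for all $b\in B$;
\item[(c)] $\sum_{g\in A\cap K^2B}w(g)\le D|KB|-1$.
\end{enumerate}
For fixed $g$, both $w(g)$ and the indicator of $p_g\ne q_g$ are nonnegative lower semicontinuous functions of $(x,y)$. Hence so is the left side of (c). Thus (a)--(c) define a closed subset of $\mathcal H\times X\times X$. Since $X\times X$ is compact, $\mathcal E(B,\eta)$ is closed.

We claim that $\mathcal E(B,\eta)$ contains no $\eta$-step family. Let $H$ be an $\eta$-step family, and let $(x,y)$ satisfy (a) and (b). Take an output $(t,c)\in KB\times[D]$. As $K$ is symmetric, $k_0t\in B$ for some $k_0\in K$.

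Suppose that no site of $A$ blocks $(t,c)$. In \eqref{eq:output}, the terms with $kt\notin A$ vanish. In every other term both points lie in $C_{k,c}$. The term $k=k_0$ is of the second kind, and by (b) its two points lie in different cells. By Lemma \ref{lem:gap} the sum is nonzero, contrary to (a).

So each of the $D|KB|$ outputs in $KB\times[D]$ is blocked by a site of $A$, and this site lies in $K^2B$. By Lemma \ref{lem:block}, (c) fails. This proves the claim.

By Lemma \ref{lem:dense}, the closed set $\mathcal E(B,\eta)$ is therefore nowhere dense. Let $\mathcal G$ be the complement of the union of the countably many sets $\mathcal E(B,1/j)$. If $H\in\mathcal G$, (a) holds and $B\subset A$ is finite and nonempty, then (b) holds for some $\eta=1/j$. Hence (c) fails, which is \eqref{eq:hall}.
\end{proof}

\begin{corollary}\label{cor:growth}
Let $H\in\mathcal G$ and $I_{f_H}(x)=I_{f_H}(y)$. For every finite $B\subset A$ and every $j\ge0$,
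\[ |K(A\cap K^{2j}B)|\ge\lambda^j|B|. \]
In particular $|K^{2j+1}B|\ge\lambda^j|B|$.
\end{corollary}

\begin{proof}
Put $B_0=B$ and $B_{j+1}=A\cap K^2B_j$. By \eqref{eq:hall} and \eqref{eq:supply}, $D|KB_j|\le\alpha|KB_{j+1}|$. Hence $|KB_j|\ge\lambda^j|B|$. Finally $B_j\subset A\cap K^{2j}B$.
\end{proof}

Define $H^0\in\mathcal H$ by $H^0_{e,c}=G_c$ and $H^0_{k,c}=0$ for $k\ne e$. By \eqref{eq:G},
\begin{equation}\label{eq:H0}
\norm{f_{H^0}-f}<\delta.
\end{equation}

\begin{remark}\label{rem:supra}
Proposition \ref{prop:main} now follows if the group generated by $K$ has subexponential growth. Take $H\in\mathcal G$ close to $H^0$ and $\tilde f=f_H$. If $I_{\tilde f}(x)=I_{\tilde f}(y)$, then Corollary \ref{cor:growth} forces $A=\emptyset$, and \eqref{eq:delta0} gives $d(x,y)<\delta$.

In an arbitrary group, Corollary \ref{cor:growth} gives a $j$ such that $|A\cap K^{2j}B|\ge2|B|$ for all finite $B\subset A$. By Hall's marriage theorem, $A$ is then empty or paradoxical. So the conclusion of Main Theorem \ref{main1} also holds for \emph{supramenable} groups, that is, groups with no nonempty paradoxical subset.
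\end{remark}

\section{Proof of Main Proposition}\label{sec:proof}

We now assume that $\Gamma$ is moderate, and keep the notation above. The order of the choices matters: the smaller of the two summands of $\tilde f$ is chosen first.

\begin{proof}[Proof of Proposition \ref{prop:main}]
\textbf{Step 1: The set $F$.}
Choose $\varepsilon>0$ with
\begin{equation}\label{eq:eps}
1+\varepsilon\le\lambda,\qquad\alpha(1+\varepsilon)+2n\varepsilon<D.
\end{equation}
Apply Definition \ref{def:moderate} to $K^3$ and $\varepsilon$. We get $F$ and $m\ge1$ with
\begin{equation}\label{eq:F}
|K^2F|\le(1+\varepsilon)|F|,\qquad|K^{2m+1}F^{-1}F|\le\varepsilon\lambda^m|F|.
\end{equation}
Corollary \ref{cor:growth}, applied to $B=A\cap F^{-1}F$, shows that
\begin{equation}\label{eq:sparse}
H\in\mathcal G,\quad I_{f_H}(x)=I_{f_H}(y)\quad\Longrightarrow\quad|A\cap F^{-1}F|\le\varepsilon|F|.
\end{equation}

\textbf{Step 2: The small summand.}
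Take any $\delta_0$-step family $H'$ indexed by $F^{-1}\times[D]$, and let $f'=f_{H'}$ be its superposition with window $F^{-1}$. By uniform continuity there is $0<\theta\le\delta_0$ such that
\[ \norm{p-q}<\theta\ \Longrightarrow\ |H'_i(p)-H'_i(q)|<\frac{\gamma(H')}{|F|}\quad\text{for all }i. \]
For a pair $(x,y)$ put
\[ A_\theta=\{g\in F^{-1}F\mid\norm{p_g-q_g}\ge\theta\}\subset A. \]
We claim:
\begin{itemize}
\item[$(*)$] If $d(x,y)\ge\delta$, $t\in F$ and $f'(tx)_c=f'(ty)_c$, then some site of $A_\theta$ blocks $(t,c)$ for $H'$.
\end{itemize}
Suppose that no site of $A_\theta$ does. Split the sum \eqref{eq:output} for $H'$ according to whether $kt\in A_\theta$. In the terms with $kt\in A_\theta$, both points lie in cells. By \eqref{eq:delta0}, the term $k=t^{-1}$ is among them, and its points $p_e,q_e$ lie in different cells. So these terms add up to at least $\gamma(H')$ in absolute value. The other terms add up to less than $\gamma(H')$, by the choice of $\theta$. The total is nonzero, a contradiction. This proves $(*)$.

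\textbf{Step 3: The large summand.}
The set
\[ P=\bigl\{(x,y)\in X\times X\bigm||A_\theta|>\varepsilon|F|\bigr\} \]
is compact, so $\Sep(P)$ is open. By \eqref{eq:sparse}, $f_H\in\Sep(P)$ for all $H\in\mathcal G$. Since $\mathcal G$ is dense, \eqref{eq:H0} shows that the open set
\[ \{H\in\mathcal H\mid f_H\in\Sep(P),\ \norm{f_H-f}<2\delta\} \]
is nonempty. By Lemma \ref{lem:dense} it contains a step family $H$, which we fix. Put
\[ \tilde f=f_H+\sigma f', \]
where $\sigma>0$ is so small that
\[ \tilde f\in\Sep(P),\qquad\sigma\norm{f'}<\delta,\qquad2\sigma\norm{f'}<\gamma(H). \]
Then $\|\tilde f-f\|<3\delta$.

\textbf{Step 4: Counting the outputs.}
Suppose that $I_{\tilde f}(x)=I_{\tilde f}(y)$ and $d(x,y)\ge\delta$. Then $(x,y)\notin P$, so $|A_\theta|\le\varepsilon|F|$.

Let $(t,c)\in F\times[D]$ be an output which no site blocks for $H$. By Lemma \ref{lem:gap}, the number $f_H(tx)_c-f_H(ty)_c$ is zero or has absolute value at least $\gamma(H)$. It also equals $-\sigma\bigl(f'(tx)_c-f'(ty)_c\bigr)$, whose absolute value is smaller than $\gamma(H)$. So both differences vanish, and $(*)$ applies.

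Thus every output in $F\times[D]$ is blocked either for $H$ by a site of $KF$, or for $H'$ by a site of $A_\theta$. By Lemma \ref{lem:block}, \eqref{eq:supply}, \eqref{eq:F} and $w\le2n$,
\begin{align*}
D|F|&\le\sum_{g\in KF}w(g)+\sum_{g\in A_\theta}w(g)\\
&\le\alpha|K^2F|+2n\varepsilon|F|\le\bigl(\alpha(1+\varepsilon)+2n\varepsilon\bigr)|F|.
\end{align*}
This contradicts \eqref{eq:eps}.
\end{proof}

This completes the proof of Main Theorem \ref{main1}.

\section{From markers to castles in nilpotent groups}\label{sec:marker}

In this section $\Gamma$ is countably infinite and virtually nilpotent, and $X$ is a free action with the marker property. By Theorem \ref{thm:Mey} (2) and Main Theorem \ref{main1}, Main Theorem \ref{main2} follows once we prove the uniform Rokhlin property.

The plan is that of \cite{Nar24}: we color $X$ outside a small set, reduce the number of colors along cyclic subgroups, and pass from colorings to castles. The ingredient which replaces commutativity is Lemma \ref{lem:stab}.

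\subsection{Markers have few symmetries}

For a marker $U\ne X$ put $h(x)=\min\{1,d(x,X\setminus U)\}$, so that $\{h>0\}=U$. For $s\in\Gamma$ define the closed set
\[ E_U(s)=\{x\in X\mid h(gsx)=h(gx)\text{ for all }g\in\Gamma\}. \]
For each $x$, the set $\{s\mid x\in E_U(s)\}$ is a subgroup of $\Gamma$. Also $E_U(asa^{-1})=aE_U(s)$.

\begin{lemma}\label{lem:stab}
For every $s\ne e$ and $\varepsilon>0$ there is a nonempty finite $L\subset\Gamma\setminus\{e\}$ such that $\ocap(E_U(s))\le\varepsilon$ for every $L$-marker $U$.
\end{lemma}

\begin{proof}
Let $N$ be a nilpotent normal subgroup of finite index. Put $N_0=\Gamma$, $N_1=N$ and $N_{j+1}=[N,N_j]$ for $j\ge1$. We prove the statement for $s\in N_j\setminus\{e\}$ by downward induction on $j$. It is vacuous for large $j$.

Suppose first that $s$ has finitely many conjugates under $N$. Then its conjugacy class in $\Gamma$ is finite, and we take this class as $L$. Given $x$, choose $g$ with $gx\in U$. Then $gsx\in(gsg^{-1})U$, so $h(gsx)=0<h(gx)$. Hence $E_U(s)=\emptyset$.

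Otherwise take $r\ge2/\varepsilon$ distinct conjugates $s_1,\dots,s_r$ of $s$ under $N$, with $r\ge2$. They are congruent modulo $N_{j+1}$, so $s_a^{-1}s_b\in N_{j+1}\setminus\{e\}$ for $a\ne b$. By induction there is $L$ such that $\ocap(E_U(s_a^{-1}s_b))\le r^{-2}$ for all $a\ne b$ and all $L$-markers $U$. We have $E_U(s_a)\cap E_U(s_b)\subset E_U(s_a^{-1}s_b)$. So every invariant measure $\mu$ satisfies
\[ r\mu(E_U(s))=\sum_a\mu(E_U(s_a))\le1+\sum_{a<b}\mu\bigl(E_U(s_a)\cap E_U(s_b)\bigr)\le2. \qedhere \]
\end{proof}

\subsection{Colorings}

An \textbf{$(s,\varepsilon)$-coloring} is a locally constant map $\chi$ from $X\setminus Z$ to a finite set, where $Z$ is closed and $\ocap(Z)<\varepsilon$, such that $\chi(sx)\ne\chi(x)$ whenever $x,sx\notin Z$. We call $Z$ the exceptional set.

\begin{lemma}\label{lem:color}
For every $s\ne e$ and $\varepsilon>0$ there is an $(s,\varepsilon)$-coloring.
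\end{lemma}

\begin{proof}
By Lemma \ref{lem:stab} there is a marker $U$ with $\ocap(E_U(s))\le\varepsilon/3$. By enlarging $L$ we can also give $U$ more than $3/\varepsilon$ disjoint translates, so that $\ocap(U)\le\varepsilon/3$. By \eqref{eq:cap} there are a finite $M\subset\Gamma$ and $\eta>0$ such that
\[ E=\{x\mid|h(gsx)-h(gx)|\le\eta\text{ for all }g\in M\} \]
has capacity smaller than $2\varepsilon/3$.

Choose pairwise disjoint finite sets $\Theta_g\subset(0,1)$, $g\in M$, each cutting $[0,1]$ into intervals shorter than $\eta$. Put $Z'=\{x\mid h(gx)\in\Theta_g\text{ for some }g\in M\}$. For every invariant $\mu$,
\[ \mu(Z')\le\sum_{g\in M}\mu(h^{-1}\Theta_g)\le\mu(U)\le\varepsilon/3. \]
Let $\chi(x)$ record, for each $g\in M$, the component of $[0,1]\setminus\Theta_g$ which contains $h(gx)$. This is locally constant outside $Z'$, and $\chi(sx)=\chi(x)$ implies $x\in E$. Take $Z=Z'\cup E$.
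\end{proof}

By taking products of colorings, we can treat finitely many elements $s$ with one coloring.

\begin{lemma}\label{lem:three}
For every $s\ne e$ and $\varepsilon>0$ there is an $(s,\varepsilon)$-coloring with values in $\Z/3$.
\end{lemma}

\begin{proof}
\textbf{Case 1: $s$ has finite order $r$.}
Take a common $(s^i,\varepsilon/r)$-coloring $\chi_0$ for $1\le i<r$, with exceptional set $Z_0$, and order its colors. Outside $Z=\bigcup_is^iZ_0$, each $\langle s\rangle$-orbit carries $r$ distinct colors. Define $j(x)\in\Z/r$ by requiring that $s^{-j(x)}x$ has the largest of them. Then $j$ is locally constant and $j(sx)=j(x)+1$. Compose $j$ with a proper $3$-coloring of the cycle $\Z/r$.

\textbf{Case 2: $s$ has infinite order.}
Choose $r>4/\varepsilon$. Take a common coloring $\chi_0$ for $s,\dots,s^r$, with ordered colors, whose exceptional set $Z_0$ is so small that $Z_1=\bigcup_{|i|\le r}s^iZ_0$ has capacity smaller than $\varepsilon/4$. Put
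\[ B=\{x\notin Z_1\mid\chi_0(x)>\chi_0(s^ix)\text{ for }0<|i|\le r\}. \]
The sets $B,sB,\dots,s^rB$ are disjoint, so $\ocap(B\cup Z_1)<\varepsilon/2$. The set $B\cup Z_1$ is closed, because $B$ is relatively closed in $X\setminus Z_1$. It meets every $\langle s\rangle$-orbit: on an orbit which misses $Z_1$, a point of largest color lies in $B$.

By \eqref{eq:cap} there is a continuous $\beta:X\to[0,1]$ which equals $1$ near $B\cup Z_1$ and whose support $Z_2$ has capacity smaller than $\varepsilon/2$. By compactness there is $R$ such that every $x$ has $\beta(s^{-i}x)=1$ for some $0\le i\le R$. So the function
\[ \nu(x)=\sum_{j\ge0}\prod_{i=0}^j\bigl(1-\beta(s^{-i}x)\bigr), \]
a variant of the tower function of \cite{Lin99}, is a finite sum and is continuous. It satisfies
\begin{equation}\label{eq:nu}
\nu(sx)=\nu(x)+1\qquad\text{if }sx\notin Z_2.
\end{equation}

Fix an irrational $\ell\in(1/2,1)$ and put $Z_3=\nu^{-1}(\ell\Z)$. Send $x\in Z_3$ to $s^{-j}x$, where $j\ge0$ is minimal with $s^{-j}x\in Z_2$. If two points have the same image, with exponents $j$ and $j'$, then by \eqref{eq:nu} their values of $\nu$ differ by $j-j'$. So $j-j'\in\Z\cap\ell\Z=\{0\}$, and the points coincide. This Borel injection is piecewise given by powers of $s$. Hence $\mu(Z_3)\le\mu(Z_2)$ for every invariant $\mu$.

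Outside $Z=Z_2\cup Z_3$ put $\chi(x)=\lfloor\nu(x)/\ell\rfloor\bmod3$. This is locally constant. Since $1<1/\ell<2$, \eqref{eq:nu} shows that the integer part increases by $1$ or $2$ from $x$ to $sx$.
\end{proof}

\subsection{Construction of castles}

\begin{proof}[Proof of Main Theorem \ref{main2}]
Let $Y$ be the space of maps $y:(\Gamma\setminus\{e\})\times\Gamma\to\Z/3$ with $y(s,sg)\ne y(s,g)$ for all $s$ and $g$. For each $s$, the graph joining $g$ to $sg$ has degree at most two. So every partial map which satisfies these constraints extends to a point of $Y$. The action $(\gamma y)(s,g)=y(s,g\gamma)$ is free, because $y(\gamma,\gamma)\ne y(\gamma,e)$ for $\gamma\ne e$.

Let a nonempty finite $K\subset\Gamma$ and $0<\varepsilon<1$ be given. By Theorem \ref{thm:KS}, $Y$ has a castle $(S_i,V_i)$ with $|KS_i\triangle S_i|<\varepsilon|S_i|$ and remainder of capacity smaller than $\varepsilon/2$. By \eqref{eq:cap} we may shrink the $V_i$ to clopen sets. By Lemma \ref{lem:sums} (1) and amenability, there is a nonempty finite $F\subset\Gamma$ such that, for each $y\in Y$, the point $ty$ lies in the remainder for at most $\varepsilon|F|/2$ elements $t\in F$.

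Membership in the $V_i$ depends only on the coordinates in some finite set $\Sigma\times W_0$. Put
\[ S=\bigcup_iS_i,\qquad M=S^{-1}(S\cup F),\qquad W=W_0M. \]
Note that $e\in M$. By Lemma \ref{lem:three}, choose for each $s\in\Sigma$ a coloring $\chi_s$ for $s$ with values in $\Z/3$, such that the union $Z$ of the exceptional sets satisfies $|W||M|\,\ocap(Z)<\varepsilon/2$.

Call $x\in X$ \emph{regular} if $Wx\cap Z=\emptyset$. For regular $x$, choose $y_x\in Y$ with $y_x(s,g)=\chi_s(gx)$ on $\Sigma\times W$. The sets
\[ V_i'=\{x\text{ regular}\mid y_x\in V_i\} \]
are open and do not depend on these choices. If $\gamma\in M$ and both $x$ and $\gamma x$ are regular, then $y_{\gamma x}$ and $\gamma y_x$ agree on $\Sigma\times W_0$. Hence
\begin{equation}\label{eq:transfer}
\gamma x\in V_i'\iff\gamma y_x\in V_i.
\end{equation}

Suppose that $gx=g'x'$ with $x\in V_i'$, $x'\in V_j'$, $g\in S_i$ and $g'\in S_j$. By \eqref{eq:transfer} with $\gamma=g'^{-1}g$, we get $gy_x\in gV_i\cap g'V_j$. So $i=j$ and $g=g'$. Thus $(S_i,V_i')$ is a castle in $X$.

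Suppose now that all points of $Mx$ are regular. If $t\in F$ and $ty_x\in gV_i$ with $g\in S_i$, then \eqref{eq:transfer} with $\gamma=g^{-1}t$ gives $tx\in gV_i'$. So $tx$ lies in the remainder of the new castle for at most $\varepsilon|F|/2$ elements $t\in F$. Integrating over $x$, we see that this remainder has capacity at most $\varepsilon/2+|W||M|\,\ocap(Z)<\varepsilon$. This proves the uniform Rokhlin property.
\end{proof}

\section{Open problems}\label{sec:open}

\begin{enumerate}
\item Does Main Theorem \ref{main1} hold for every amenable group, or for every countable group? We have not settled even $\Z\wr\Z$. Proposition \ref{prop:hall} is valid in all groups, but paradoxical sets exist in every group containing a free subsemigroup of rank two. Section \ref{sec:proof} excludes them only when $F^{-1}F$ can be controlled. Glasner and Liu \cite{GlL26} recently passed from subexponential growth to all amenable groups in the related comparison problem for zero dimensional actions. We do not know how to do the same here.

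\item Does every free minimal action of an amenable group satisfy $\dim(X,T)=\mdim(X)$? Nilpotency was used only in Lemma \ref{lem:stab}. A positive answer would extend Theorem \ref{thm:GQT} to the free minimal actions of all moderate groups.
\end{enumerate}

\begin{thebibliography}{GLM25}

\bibitem[Bas72]{Bas72}
H. Bass, The degree of polynomial growth of finitely generated nilpotent groups, Proc. London Math. Soc. \textbf{25} (1972) 603--614.

\bibitem[DZ23]{DZ23}
T. Downarowicz, G. Zhang, Symbolic extensions of amenable group actions and the comparison property, Mem. Amer. Math. Soc. \textbf{281} (2023).

\bibitem[DL25]{DL25}
A. Dranishnikov, M. Levin, A free $\Z$-action by isometries on a compact metric space which is not embeddable into a cubical shift, arXiv:2508.14628.

\bibitem[GlL26]{GlL26}
E. Glasner, C. Liu, Comparison and almost finiteness for actions of amenable groups, arXiv:2609.23702.

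\bibitem[Gro99]{Gro99}
M. Gromov, Topological invariants of dynamical systems and spaces of holomorphic maps: I, Math. Phys. Anal. Geom. \textbf{2} (1999) 323--415.

\bibitem[GLM25]{GLM25}
Y. Gutman, M. Levin, T. Meyerovitch, Equivariant embedding of finite-dimensional dynamical systems, Math. Ann. (2025).

\bibitem[GuL26]{GuL26}
Y. Gutman, C. Liu, Generic sharp shift embedding for amenable group actions with the uniform Rokhlin property and comparison, arXiv:2609.31735.

\bibitem[GQT19]{GQT19}
Y. Gutman, Y. Qiao, M. Tsukamoto, Application of signal analysis to the embedding problem of $\Z^k$-actions, Geom. Funct. Anal. \textbf{29} (2019) 1440--1502.

\bibitem[GT20]{GT20}
Y. Gutman, M. Tsukamoto, Embedding minimal dynamical systems into Hilbert cubes, Invent. Math. \textbf{221} (2020) 113--166.

\bibitem[Kah75]{Kah75}
J.-P. Kahane, Sur le th\'eor\`eme de superposition de Kolmogorov, J. Approx. Theory \textbf{13} (1975) 229--234.

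\bibitem[KS20]{KS20}
D. Kerr, G. Szab\'o, Almost finiteness and the small boundary property, Comm. Math. Phys. \textbf{374} (2020) 1--31.

\bibitem[Kol57]{Kol57}
A.N. Kolmogorov, On the representation of continuous functions of many variables by superposition of continuous functions of one variable and addition, Dokl. Akad. Nauk SSSR \textbf{114} (1957) 953--956.

\bibitem[Lev23]{Lev23}
M. Levin, Finite-to-one equivariant maps and mean dimension, preprint, 2023.

\bibitem[Lin99]{Lin99}
E. Lindenstrauss, Mean dimension, small entropy factors and an embedding theorem, Inst. Hautes \'Etudes Sci. Publ. Math. \textbf{89} (1999) 227--262.

\bibitem[LT14]{LT14}
E. Lindenstrauss, M. Tsukamoto, Mean dimension and an embedding problem: an example, Israel J. Math. \textbf{199} (2014) 573--584.

\bibitem[LW00]{LW00}
E. Lindenstrauss, B. Weiss, Mean topological dimension, Israel J. Math. \textbf{115} (2000) 1--24.

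\bibitem[Mey26]{Mey26}
T. Meyerovitch, A new notion of dimension for dynamical systems and shift embeddability, arXiv:2601.13161.

\bibitem[Nar24]{Nar24}
P. Naryshkin, URP, comparison, mean dimension, and sharp shift embeddability, arXiv:2410.01757.

\bibitem[Ost65]{Ost65}
P.A. Ostrand, Dimension of metric spaces and Hilbert's problem 13, Bull. Amer. Math. Soc. \textbf{71} (1965) 619--622.

\bibitem[Seg83]{Seg83}
D. Segal, Polycyclic groups, Cambridge University Press, 1983.

\bibitem[Shi26]{Shi26}
R. Shi, A sharp embedding theorem for topological dynamical systems, arXiv:2609.05664.

\bibitem[TTY22]{TTY22}
M. Tsukamoto, M. Tsutaya, M. Yoshinaga, $G$-index, topological dynamics and the marker property, Israel J. Math. \textbf{251} (2022) 737--764.

\end{thebibliography}

\end{document}
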